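\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{qs}{Question}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\spin}{spin}
\newcommand{\ab}[1]{\mathcal A_{#1}}
\newcommand{\IH}{I\!H}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\E{\mathbb E}\def\HH{\mathbb H}\def\pu{\bullet}
\def\fs{\mathfrak s}\def\fg{\mathfrak g}\def\fk{\mathfrak k}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fl{\mathfrak l}\def\fu{\mathfrak u}
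\numberwithin{equation}{section}

\begin{document}
\title[The dual group and motivated classes on $\mathcal A_g$]
{The dual group and motivated classes in the cohomology of $\mathcal A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Lefschetz $\mathfrak{sl}_2$ on the intersection cohomology of Siegel modular varieties to a product of symplectic and orthogonal Lie algebras, acting by motivated correspondences. This splits the cohomology, as a motive, in the way the Langlands dual group predicts. We then show that the Tate classes predicted for a large family of Arthur parameters are motivated, hence absolute Hodge classes. For $g=7$ and all $g\ge9$ we obtain such classes of codimension $2g-5$ on $\ab g$ outside the ideal generated by tautological classes and by all classes supported on special subvarieties.
\end{abstract}
\maketitle

\section{Introduction and plan}

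In small genus the cohomology of the moduli space $\ab g$ of principally polarized abelian varieties, and of its compactifications, can be studied by cutting these spaces into strata. In this way Hulek and Tommasi \cite{HT} showed that the cohomology of the second Voronoi compactification of $\ab4$ is algebraic outside the middle degree. Ji and Payne \cite{JP} have recently computed the cohomology of $\ab4$ and $\ab5$.

For general $g$ the main source of information is the trace formula. Arthur \cite{Ar1} and Kottwitz \cite{Ko} conjectured a description of the intersection cohomology of the Satake compactification by spin representations of the dual group. Ta\"ibi \cite{Ta} proved it in level one for $\ell$-adic Galois representations. Canning, Petersen and Ta\"ibi \cite{CPT} deduced that smooth toroidal compactifications have cohomology of Tate type exactly when $g\le6$. They also found that in genus $7$ and degree $22$ the intersection cohomology consists of ten Tate classes and the symmetric square of the Galois representation of the cusp form $\Delta$.

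These methods determine Frobenius eigenvalues and Hodge numbers. They do not determine the rational Hodge structure, still less the motive. Thus the following problem remains.

\begin{qs}
Do the splittings and the Tate classes predicted by the dual group exist in Betti cohomology? If so, are these classes explained by the Hodge bundle, the boundary and the special subvarieties?
\end{qs}

We answer the first part positively in wide generality, and the second part negatively. We work with Andr\'e's motivated cycles \cite{An}. They are absolute Hodge classes and $\ell$-adic Tate classes, and they are algebraic if the Lefschetz standard conjecture holds.

Theorem~\ref{action} says that the odd Chern characters of the Hodge bundle and the dual Lefschetz operator generate an action of a large semisimple Lie algebra, in every genus and level. Its isotypic components are submotives. Theorem~\ref{classes} produces entire representations of this Lie algebra which consist of motivated classes. Theorem~\ref{exotic} shows that some of these classes escape the standard constructions of cycles. It also gives a homologically non-trivial algebraic cycle in the boundary which is orthogonal to all these constructions. These three theorems are unconditional. Only Corollary~\ref{kottwitz}, which compares them with the predictions, uses Arthur's classification \cite{Ar2}; see \cite{CPT} for its present status. We do not prove that the new classes are algebraic.

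Two ideas are involved. The first is that characteristic classes act on the cohomology of a Grassmannian through the centralizer of a principal nilpotent element of the dual group. This is due to Ginzburg \cite{Gi}. We combine it with the theory of Vogan and Zuckerman \cite{VZ}, in the spirit of the Lie algebra of Looijenga and Lunts \cite{LL}. The action of Chern classes on the cohomology of Shimura varieties was exploited earlier in \cite{Ve} and \cite{BMM}. To let them act on intersection cohomology we use the lifts of Goresky and Pardon \cite{GP}.

The second idea is that the fibre of a toroidal compactification over a zero-dimensional cusp is a union of toric varieties. Hence a simple submotive which survives near that cusp is a Tate motive. We obtain surviving classes from residues of Eisenstein series. Here we follow Harder's method of restriction to the boundary, in the form developed for residual classes by Rohlfs and Speh \cite{RS}. Related residues are constructed in \cite{Moe,GS}.

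Among our parameters, those of the form $f[2]\oplus[2g-3]$ contribute from codimension $g-1$ on. This is the codimension of the Noether--Lefschetz cycles studied in \cite{GGI}. Ichino and Prasanna \cite{IP} obtained Hodge classes from non-tempered parameters on a group of small rank. Residual classes on orthogonal Shimura varieties are discussed as a test for cycle constructions in \cite{Mos}.

Section~\ref{s:main} contains the main theorems and deduces them from five propositions, which are proved in Sections~\ref{s:chern}--\ref{s:special}. The appendix contains the computations on Grassmannians.

\subsection*{Notation}\

\noindent
\begin{tabular}{lp{9.3cm}}
$N$ & $g(g+1)/2$, where $g\ge2$\\
$\ab g(n)$ & quotient of Siegel space $\HH_g$ by the principal congruence subgroup $\Gamma(n)$\\
$\E$, $\lambda_i$ & Hodge bundle and its Chern classes\\
$U$, $Y$ & $\ab g(n)$ for some $n\ge3$, and its Satake compactification\\
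$\varphi\colon X\to Y$ & a smooth projective toroidal compactification of $U$ with normal crossing boundary\\
$\IH^\pu(\ab g(n))$ & rational intersection cohomology of the Satake compactification\\
$\Gamma_S(n)$ & stabilizer in $\Gamma(n)$ of the standard Lagrangian\\
$\res$ & restriction to $H^\pu(\Gamma_S(n))$ of a class on $\ab g(n)$, on $X$, or in $\IH^\pu$\\
$\fg=\fk\oplus\fp$ & complexified Cartan decomposition for $\Sp_{2g}(\R)\supset K=U(g)$\\
$\LG_h$ & Grassmannian of Lagrangians in $\C^{2h}$
\end{tabular}
\smallskip

Motives are Andr\'e's motives over $\C$. They form a semisimple Tannakian category. We identify a motive with its Betti realization and mostly omit Tate twists. By \cite{dCM}, the perverse filtration of $\varphi$ and the decomposition of its graded pieces by supports are motivated. So $\IH^\pu(\ab g(n))$ is a subquotient motive of $H^\pu(X)$. For $n\le2$ we take invariants under a finite group.

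\section{Main theorems}\label{s:main}

Let $V_d=\Q[x]/(x^d)$, with the bilinear form $(x^a,x^b)=(-1)^a\delta_{a+b,d-1}$. Let $\fs_d$ be the Lie algebra of this form. It is the split algebra $\mathfrak{sp}_d$ for $d$ even and $\mathfrak{so}_d$ for $d$ odd. For odd $k$ it contains the multiplication $e_k$ by $x^k$. There is an $\mathfrak{sl}_2$-triple $(e_1,\mathsf H,\Lambda)$ in $\fs_d$ with $\mathsf Hx^a=(2a-d+1)x^a$. We identify $\fs_3$ with $\fs_2$ by these triples and set
$$
\fs=\fs_2\times\fs_4\times\fs_5\times\fs_6\times\dots\times\fs_{2g+1}.
$$
We regard $e_k,\mathsf H,\Lambda$ as diagonal elements of $\fs$. If $W$ is an irreducible $\fs$-module, the lowest eigenvalue $-\ell(W)$ of $\mathsf H$ has multiplicity one. We make $W$ a Tate motive by declaring the eigenspace for $2j-\ell(W)$ to be a sum of copies of $\Q(-j)$.

\begin{thm}\label{action}
For all $g$ and $n$ there is a unique action of $\fs$ on $\IH^\pu(\ab g(n))$ in which $e_k$ is the cup product with $\frac{k!}2\ch_k(\E)$ and $\mathsf H$ acts on $\IH^j$ by $j-N$. It commutes with the Hecke operators and is given by motivated correspondences. The multiplicity space $M_W$ of an irreducible module $W$ is a submotive of $\IH^{N-\ell(W)}$, and
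$$
\IH^\pu(\ab g(n))\cong\bigoplus_WM_W\otimes W
$$
as motives, in particular as rational Hodge structures.
\end{thm}

Next we specify the parameters which give Tate classes. For $1\le i\le t$ let $\pi_i$ be an everywhere unramified, self-dual cuspidal representation of $\GL_{2a_i}$ over $\Q$. Assume that $\pi_i$ is symplectic, that is, $L(s,\pi_i,\wedge^2)$ has a pole at $s=1$. Assume also that $\pi_{i,\infty}$ is induced from discrete series of $\GL_2(\R)$ of weights $2w_{ij}+1$, where $w_{ij}\in\frac12+\Z_{\ge0}$ and $1\le j\le a_i$. We call the formal sum
\begin{equation}\label{psi}
\psi=\pi_1[2m_1]\oplus\dots\oplus\pi_t[2m_t]\oplus[2h+1]
\end{equation}
\emph{admissible} if
\begin{itemize}
\item[(a)] the intervals of $2m_i$ integers centred at the $w_{ij}$ partition $\{h+1,\dots,g\}$;
\item[(b)] $L(\frac12,\pi_i)\ne0$ for those $i$ with $m_i>h$.
\end{itemize}
As usual $\pi[d]$ stands for $\pi|\cdot|^{(d-1)/2}\oplus\dots\oplus\pi|\cdot|^{(1-d)/2}$. Thus $\psi$ determines Satake parameters for $\Sp_{2g}$, and a Hecke eigenspace $\IH^\pu_\psi\subset\IH^\pu(\ab g)\otimes\overline\Q$. Put
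$$
R_\psi=N-\sum_ia_im_i^2-\frac{h(h+1)}2 .
$$
Let $W_\psi$ be the irreducible $\fs$-module of highest weight $\sum_ia_i\varpi_{2m_i}+\varpi_{2h+1}$. Here $\varpi_d$ is the last fundamental weight of $\fs_d$, and $\varpi_1=0$.

\begin{thm}\label{classes}
If $\psi$ is admissible, then $\IH^\pu_\psi$ contains a copy of $W_\psi\otimes\overline\Q$ which consists of motivated classes with coefficients in $\overline\Q$. Its lowest weight vector $\alpha$ has degree $R_\psi$ and satisfies $\res\alpha\ne0$. In particular $\alpha$ is non-zero in $H^\pu(\ab g;\overline\Q)$.
\end{thm}

For example, let $3m\le g$ and let $f$ be a cuspidal eigenform of weight $2g-2m+2$ for $\SL_2(\Z)$. Then $f[2m]\oplus[2g-4m+1]$ is admissible. It gives $2^{g-2m}\frac1{m+2}\binom{2m+2}{m+1}$ independent motivated classes, starting in degree $m(2g-3m+1)$.

Let $J\subset H^\pu(U;\Q)$ be the ideal generated by $\lambda_1,\dots,\lambda_g$ and by all classes that vanish on the complement of a finite union of proper special subvarieties.

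\begin{thm}\label{exotic}
Let $g=7$ or $g\ge9$, and let $n\ge3$ be arbitrary.
\begin{enumerate}
\item There is a space of motivated classes in $\IH^{4g-10}(\ab g)$, of dimension $\dim S_{2g-2}(\SL_2(\Z))>0$, which injects into $H^\pu(U;\Q)/J$.
\item There is a homologically non-trivial algebraic cycle $\zeta$ of dimension $2g-5$ on $X$, supported over a zero-dimensional cusp, which is orthogonal to every Hodge class whose restriction to $U$ lies in $J$.
\end{enumerate}
\end{thm}

In particular $\zeta$ is orthogonal to all cycles in the boundary, to all cycles in closures of proper special subvarieties, and to all products of cycles with $\lambda$-classes. If homological and numerical equivalence agree on $X$, there must therefore be a Hodge generic subvariety of codimension $2g-5$ in $U$ whose class is not in $J$.

Finally we compare with the prediction of Arthur and Kottwitz. Their decomposition $\IH^\pu(\ab g)\otimes\overline\Q=\bigoplus\IH^\pu_\psi$ runs over parameters $\psi=\pi_0[d_0]\oplus\dots\oplus\pi_t[d_t]$. Here $\pi_i$ is self-dual cuspidal on $\GL_{n_i}$, and $n_id_i$ is odd only for $i=0$. Let $\mathcal L_\psi$ be the product of the groups $\Sp_{n_i}$ for $d_i$ even and $\mathrm{Spin}_{n_i}$ for $d_i$ odd. It commutes with $\fs$ on the standard representation $\C^{2g+1}=\bigoplus\C^{n_i}\otimes V_{d_i}$ of the dual group. The predicted form of $\IH^\pu_\psi$ is
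$$
S_\psi=\spin(\C^{n_0}\otimes V_{d_0})\otimes\bigotimes_{i\ge1}\spin^{\pm}(\C^{n_i}\otimes V_{d_i}),
$$
with signs given by the multiplicity formula. The Tate classes forced by the shape of $\psi$ are the invariants of $\mathcal L_\psi$. We call $\psi$ \emph{separated} if the $d_i>1$ are distinct and do not include both $2$ and $3$. In this case $\fs$ maps onto the centralizer of $\mathcal L_\psi$ in $\mathfrak{so}_{2g+1}$.

\begin{cor}\label{kottwitz}
Assume Arthur's classification. For every $\psi$ the $\fs$-module $\IH^\pu_\psi\otimes\C$ is isomorphic to $S_\psi$. Hence $\IH^\pu_\psi\cong\bigoplus_WM_{\psi,W}\otimes W$ with motives $M_{\psi,W}$ of rank $\dim\Hom_\fs(W,S_\psi)$. If $\psi$ is admissible and separated, the classes of Theorem~\ref{classes} correspond to all the invariants of $\mathcal L_\psi$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{action}]
We may assume $n\ge3$. By Zucker's conjecture \cite{Lo1,SS} and \cite{BC},
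\begin{equation}\label{L2}
\IH^\pu(\ab g(n))\otimes\C=H^\pu_{(2)}(U)=\bigoplus_\Pi H^\pu(\fg,K;\Pi),
\end{equation}
where $\Pi$ runs through the discrete spectrum of $\Gamma(n)\backslash\Sp_{2g}(\R)$, with multiplicities. By Proposition~\ref{chern}, the product with the invariant form $\ch_k(\E)$ is a morphism of motives $\IH^j\to\IH^{j+2k}(k)$. By Proposition~\ref{local}, these products and the grading are part of an action of $\fs\otimes\C$ on each summand of \eqref{L2}. This action commutes with the Hecke operators, which act on the multiplicity spaces.

The third member of an $\mathfrak{sl}_2$-triple is determined by the first two. Hence $\Lambda$ is rational, and it is invariant under the motivic Galois group up to the appropriate Tate twist. So it is motivated. By Lemma~\ref{generate} the $e_k$ and $\Lambda$ generate $\fs$. Thus the action is unique, rational and motivated.

The projector onto the $W$-isotypic component comes from the enveloping algebra of $\fs$ and preserves degrees. So the part $M_W$ of this component in degree $N-\ell(W)$ is a submotive. Choose a basis of $W$ by applying homogeneous elements of the enveloping algebra to a lowest weight vector. The same elements define an isomorphism of motives from $M_W\otimes W$ onto the isotypic component.
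\end{proof}

\begin{proof}[Proof of Theorem~\ref{classes}]
Write $R=R_\psi$. Proposition~\ref{residual} gives a class $\alpha_0\in\IH^R_\psi\otimes\C$ with $\res\alpha_0\ne0$. It is the class of lowest degree in the cohomology of a representation $A_\fq$ with Levi group $\prod U(m_i,m_i)^{a_i}\times\Sp_{2h}(\R)$. By Proposition~\ref{local} it is a tensor product of lowest weight vectors, namely of the vectors $1\wedge x\wedge\dots\wedge x^{m_i-1}$ and the lowest spinor. So it generates a copy of $W_\psi$, that is, $\alpha_0\in M_{W_\psi}\otimes\C$.

Write $\IH^R(\ab g)=A\oplus B$, where $A$ is the space of motivated classes and $B$ is the sum of the other isotypic submotives. The projection to $A$ preserves every submotive and commutes with the Hecke operators, since these are motivated by Proposition~\ref{chern}. By Proposition~\ref{cusp} we have $\res B=0$. Projecting $\alpha_0$, we see that $\res$ is non-zero on $\IH^R_\psi\cap\big((A\cap M_{W_\psi})\otimes\overline\Q\big)$. Take $\alpha$ in this space with $\res\alpha\ne0$. By Theorem~\ref{action} it generates a copy of $W_\psi\otimes\overline\Q$ consisting of motivated classes.
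\end{proof}

\begin{proof}[Proof of Theorem~\ref{exotic}]
For each cuspidal eigenform $f$ of weight $2g-2$ the parameter $f[4]\oplus[2g-7]$ is admissible, with $R_\psi=4g-10$. The restrictions $\res\alpha_0$ for different $f$ are linearly independent by Proposition~\ref{residual}. In the notation of the last proof we get $\dim\res A\ge\dim S_{2g-2}(\SL_2(\Z))$. Restriction from $\Gamma_S(1)$ to $\Gamma_S(n)$ is injective in rational cohomology. On the other hand $\res$ kills every Hodge class of degree $4g-10$ in $J$, by Proposition~\ref{special}. This proves (1).

For (2), choose a linear form $l$ on $H^{4g-10}(\Gamma_S(n);\Q)$ which does not vanish on $\res A$. Then $l\circ\res$ is a non-zero linear form on $H^{4g-10}(X;\Q)$. By Proposition~\ref{cusp} it is given by a homology class on a union $T$ of smooth projective toric varieties lying over the cusp. The homology of $T$ is algebraic, and this gives $\zeta$.
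\end{proof}

\begin{proof}[Proof of Corollary~\ref{kottwitz}]
The multiplicity formula in level one \cite{Ar2,AMR,Ta} says that the $\psi$-part of the discrete spectrum is the sum of the representations $A_\fq$ with Levi groups
$$
\Sp_{d_0-1}(\R)\times\prod_{i=0}^t\prod_{j=1}^{\lfloor n_i/2\rfloor}U(p_{ij},d_i-p_{ij}).
$$
There is one summand for each family $(p_{ij})$ such that $\sum_jp_{ij}$ has a prescribed parity for every $i\ge1$. For $i\ge1$, the space $\C^{n_i}\otimes V_{d_i}$ has a maximal isotropic $\fs$-submodule $V_{d_i}^{\oplus n_i/2}\otimes\C$. Its half-spin representations are therefore the even and odd parts of $(\bigwedge^\pu V_{d_i})^{\otimes n_i/2}$. In the same way the factor for $i=0$ is $(\bigwedge^\pu V_{d_0})^{\otimes(n_0-1)/2}\otimes\spin(V_{d_0})$. Proposition~\ref{local} now gives the first claim, and Theorem~\ref{action} gives the second.

By skew Howe duality \cite{Ho}, the invariants of $\Sp_{2a}$ in $\spin(\C^{2a}\otimes V_{2m})$ form the irreducible $\fs_{2m}$-module of highest weight $a\varpi_{2m}$, and this module occurs nowhere else. For separated $\psi$ of the form \eqref{psi}, the invariants of $\mathcal L_\psi$ are thus the unique copy of $W_\psi$ in $\spin(\C^{2g+1})$. This gives the last claim.
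\end{proof}

\begin{rem}
For $g=7$ and $\psi=\Delta[4]\oplus[7]$ the corollary gives an isomorphism of motives
$$
\IH^\pu_\psi\cong\big(M\oplus\Q(-9)\oplus\Q(-10)\oplus\dots\oplus\Q(-13)\big)\otimes H^\pu(\LG_3),
$$
with $M$ of rank $3$ and weight $22$. In degree $22$ this contains three motivated classes. Together with the seven tautological ones they account for the ten Tate classes of \cite{CPT}.
\end{rem}

\begin{rem}
If $d_i$ is odd for some non-trivial $\pi_i$, then the element $-1$ of $\mathrm{Spin}_{n_i}$ acts on $S_\psi$ by $-1$, and there are no invariants. So only parameters of the shape \eqref{psi} force Tate classes. Among these our result is incomplete in two cases. We obtain nothing if (b) fails. If $\psi$ is not separated, we obtain only the summand $W_\psi$ of the invariants.
\end{rem}

\section{Chern classes on the Satake compactification}\label{s:chern}

\begin{prop}\label{chern}
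Under \eqref{L2}, the wedge product with the invariant form $\ch_k(\E)$ is a morphism of motives $\IH^j\to\IH^{j+2k}(k)$. The Hecke operators are endomorphisms of the motive $\IH^j$.
\end{prop}

The lifts of Chern classes to $Y$ are due to Goresky and Pardon \cite{GP}; see also \cite{Zu,Lo2,EH}. We need to know that they act on $L^2$-cohomology as the invariant forms do. For this reason we give a version of their patching construction in which all forms are bounded.

\begin{proof}
A point of $\HH_g$ gives a complex structure $I$ on $\R^{2g}$, and a Euclidean metric for which the symplectic form identifies $\Z^{2g}$ isometrically with its dual. Let $\mu_1\le\dots\le\mu_{2g}$ be the slopes of the canonical polygon of this lattice \cite{Gr}. Put $\delta_r=\mu_{r+1}-\mu_r$ for $1\le r\le g$. These functions are $\Sp_{2g}(\Z)$-invariant and Lipschitz.

Where $\delta_r>0$, the canonical filtration has a locally constant step $F_r$ of rank $r$. By self-duality $F_r^\perp$ is the step of rank $2g-r$, so $F_r$ is isotropic. Passing to $F_r^\perp/F_r$ is the holomorphic projection $p_r$ onto a boundary component $\HH_{g-r}$. The slopes of $F_r^\perp/F_r$ are $\mu_{r+1},\dots,\mu_{2g-r}$. Hence $\delta_s=p_r^*\delta_{s-r}$ for $s>r$.

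The fibre of $\E^\vee$ is $(\R^{2g},I)$. Where $\delta_r>0$, it is the orthogonal sum of $F_r\otimes\C$ and the pull-back under $p_r$ of the corresponding bundle in genus $g-r$. Let $\nabla_r$ be the sum of the flat connection on the first summand and the pull-back of the invariant connection on the second. Let $\nabla_0$ be the invariant connection on $\E^\vee$. The form $\nabla_r-\nabla_0$ is invariant under the real stabilizer of $F_r\otimes\R$, which is transitive on $\HH_g$. So this form and its covariant derivative are bounded.

Choose a smooth function $\theta$ with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. Define a partition of unity and a Lipschitz connection on $U$ by
$$
\chi_0=\prod_{s\ge1}(1-\theta(\delta_s)),\qquad
\chi_r=\theta(\delta_r)\prod_{s>r}(1-\theta(\delta_s)),\qquad
\nabla^{(g)}=\sum_{r=0}^g\chi_r\nabla_r .
$$
The Chern--Simons formula gives
\begin{equation}\label{CS}
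\ch_k(\nabla^{(g)})-\ch_k(\nabla_0)=d\eta,
\end{equation}
with $\eta$ and $d\eta$ bounded for the invariant metric. On the set $\delta_r>2$ only the $\nabla_s$ with $s\ge r$ contribute. There $\nabla^{(g)}$ preserves $F_r\otimes\C$, is flat on it, and induces $p_r^*\nabla^{(g-r)}$ on the quotient. So for $k>0$ we have
\begin{equation}\label{control}
\ch_k(\nabla^{(g)})=p_r^*\ch_k(\nabla^{(g-r)})\quad\text{where }\delta_r>2.
\end{equation}
As one approaches a point of $Y$ in a stratum of genus $g-r$, the minimum of the lattice dual to the vanishing cycles tends to infinity, while the image under $p_r$ converges. Hence $\delta_r\to\infty$, and \eqref{control} holds near such a point.

Let $\mathcal C^\pu$ be the following complex of sheaves on $Y$. Its sections are the locally bounded forms on $U$, with locally bounded differential, which near each boundary point are the pull-back under $p_r$ of such a form on the stratum. The stalk of $\mathcal C^\pu$ at a point is the stalk of the complex of these forms on its stratum. By the Poincar\'e lemma $\mathcal C^\pu$ resolves $\C_Y$. Thus $\ch_k(\nabla^{(g)})$ defines a class $c\in H^{2k}(Y;\C)$. The maps $p_r$ have bounded derivative, so the $L^2$-complex is a module over $\mathcal C^\pu$. Hence $c$ acts on $H^\pu_{(2)}(U)$ by the wedge product with $\ch_k(\nabla^{(g)})$. By \eqref{CS} this is also the wedge product with $\ch_k(\nabla_0)$.

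Near a fibre of $\varphi$ the map $p_r$ extends to a submersion on $X$. So $\ch_k(\nabla^{(g)})$ is a bounded closed form on $X$, and it represents $\varphi^*c$. The invariant metric is dominated by a metric of Poincar\'e type on $U\subset X$, which is complete and of finite volume. Stokes' theorem therefore gives $\int_Ud\eta\wedge\beta=0$ for every smooth closed form $\beta$ on $X$. By \cite{Mu}, the current $\ch_k(\nabla_0)$ represents $\ch_k$ of the canonical extension of $\E^\vee$. Hence $\varphi^*c$ is this algebraic class.

The cup product with $\varphi^*c$ commutes with all maps induced by morphisms of complexes on $Y$. So it respects the perverse filtration and the supports, and it induces the product with $c$ on the subquotient $\IH^\pu$. This proves the first claim.

A Hecke correspondence consists of two finite maps $Y'\to Y$. Both lift to a suitable toroidal compactification $X'\to X$. The resulting algebraic correspondence on $H^\pu(X)$ comes from an endomorphism of $R\varphi_*\Q$. It induces the usual Hecke operator on $\IH^\pu$, because a morphism between intersection complexes is determined by its restriction to $U$; one applies this to the pull-back and to the push-forward.
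\end{proof}

\section{Cohomological representations}\label{s:local}

We recall the results of \cite[Theorems 2.5, 3.3, 4.1]{VZ}. Let $\xi\in\fk$ be a Hermitian matrix with eigenvalues $y_1,\dots,y_g$. Let $\fl$ be its centralizer in $\fg$, let $\fu$ be the sum of its positive eigenspaces, and put $\fq=\fl\oplus\fu$. The real Levi group and the compact dual of its symmetric space are
$$
L=\prod_jU(p_j,d_j-p_j)\times\Sp_{2h}(\R),\qquad
\check D_L=\prod_j\Gr(p_j,d_j)\times\LG_h.
$$
Here $h$ counts the zeros among the $y_k$. Each non-zero absolute value gives a unitary factor, whose signature counts the two signs. Put $R=\dim\fu\cap\fp=N-\dim\check D_L$, and let $u$ span $\bigwedge^R(\fu\cap\fp)$.

There is an irreducible module $A_\fq$ whose only $K$-type in common with $\bigwedge^\pu\fp$ is the one generated by $u$, and this $K$-type determines $A_\fq$ among such modules. Every irreducible unitary module with non-zero $(\fg,K)$-cohomology is some $A_\fq$. Moreover $\phi\mapsto\phi(u\wedge\cdot\,)$ is an isomorphism
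\begin{equation}\label{VZ}
H^j(\fg,K;A_\fq)=\Hom_K({\textstyle\bigwedge^j}\fp,A_\fq)\longrightarrow
\Hom_{L\cap K}({\textstyle\bigwedge^{j-R}}(\fl\cap\fp),\C)=H^{j-R}(\check D_L;\C).
\end{equation}

\begin{prop}\label{local}
There is an isomorphism
$$
H^\pu(\fg,K;A_\fq)\cong\bigotimes_j{\textstyle\bigwedge^{p_j}}V_{d_j}\otimes\spin(V_{2h+1})\otimes\C
$$
under which the product with $\frac{k!}2\ch_k(\E)$ becomes $e_k$ for every odd $k$, and the degree minus $N$ becomes $\mathsf H$.
\end{prop}

\begin{proof}
An invariant form $\omega$ is annihilated by $\xi$. So it vanishes on any product of vectors of $\fq\cap\fp$ with at least one factor in $\fu$. Expanding $(\omega\wedge\phi)(u\wedge\cdot\,)$, we find that \eqref{VZ} turns the product with $\omega$ into the product with $\omega|_{\fl\cap\fp}$.

By Chern--Weil theory the restriction of $\ch_k(\E)$ corresponds to $\ch_k(S^\vee)$, where $S$ is the tautological Lagrangian bundle on $\check D_L\subset\LG_g$. A change of conventions multiplies this class by the $k$th power of a constant, which is absorbed by rescaling \eqref{VZ} degree by degree. The bundle $S$ is a direct sum over the factors of $\check D_L$. On $\Gr(p,d)$ it is $Q^\vee\oplus S'$, where $S'$ and $Q$ are the tautological subbundle and quotient. For odd $k$ this gives $\ch_k(S^\vee)=2\ch_k(S'^\vee)$. The claim now follows from Lemma~\ref{grass} and the K\"unneth formula.
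\end{proof}

\section{Residual classes}\label{s:res}

In this section $\psi$ is admissible and $R=R_\psi$. Automorphic forms are of level one, induction is normalized, and $L$-functions are taken without their archimedean factors.

\begin{prop}\label{residual}
The discrete spectrum of $\Sp_{2g}(\Z)\backslash\Sp_{2g}(\R)$ contains a module $\Pi\cong A_\fq$ with Hecke eigenvalues $\psi$ and Levi group $\prod U(m_i,m_i)^{a_i}\times\Sp_{2h}(\R)$, such that a generator $\alpha_0$ of $H^R(\fg,K;\Pi)$ satisfies $\res\alpha_0\ne0$. For distinct parameters with the same numbers $m_i$ and $w_{ij}$ these restrictions are linearly independent.
\end{prop}

\subsection{Construction of the residues}

We build $\psi$ from $[2h+1]$ through parameters $\psi'=\bigoplus\pi_i[2j_i]\oplus[2h+1]$, raising one of the $j_i$ by one at each step. The step $j_i\mapsto j_i+1$ is attached to the representation $\pi_i|\det|^{-j_i-1/2}$. Let $\tau'$ be the tensor product of the representations attached to the steps leading to $\psi'$, the latest first, and of the trivial representation of $\Sp_{2h}$. It lives on the Levi factor of a standard parabolic subgroup $Q'$ of a symplectic group. By (a), the coordinates of the infinitesimal character of $\Ind_{Q'}\tau'$ are non-zero and have distinct absolute values. So this character is regular. For $\psi'=\psi$ it is that of the trivial representation, and we write $\tau$ and $Q=MN_Q$.

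\begin{lem}\label{residue}
For each $\psi'$ there is an irreducible module $\Pi'$ of square-integrable automorphic forms with Hecke eigenvalues $\psi'$ and the following properties.
\begin{enumerate}
\item[(i)] All cuspidal components of its constant terms are induced from permutations of the $\pi_i|\det|^{-s}$, for $s=\frac12,\dots,j_i-\frac12$, and of $|\cdot|^{-1},\dots,|\cdot|^{-h}$.
\item[(ii)] The component of the constant term along $Q'$ which has the infinitesimal character of $\tau'$ is an embedding $\Pi'\to\Ind_{Q'}\tau'$.
\end{enumerate}
\end{lem}

\begin{proof}
For $[2h+1]$ take the constant functions. Given $\Pi'$, let $\pi=\pi_i$ and $s_0=j_i+\frac12$. Consider the Eisenstein series $E(\phi,s)$ induced from $\pi|\det|^s\otimes\Pi'$ on a maximal parabolic subgroup $P$. We use the formula for constant terms \cite[II.1.7]{MW}. We also use the following facts \cite{JS,Sh}, for $\sigma=1$ or $\sigma=\pi_l$. The completed function $L(s,\pi\times\sigma)$ has no zeros with $\operatorname{Re}s\ge1$ or $\operatorname{Re}s\le0$. Its only poles are simple poles at $0$ and $1$, which occur exactly when $\sigma=\pi$.

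The cuspidal components of the constant terms of $E(\phi,s)$ arise from those of $\Pi'$ by inserting $\pi|\det|^{s}$ or $\pi|\det|^{-s}$. In the first case the intertwining operator moves $\pi|\det|^s$ past representations $\sigma|\det|^{-t}$ with $t\ge\frac12$. Each move contributes the factor $L(s+t,\pi\times\sigma)/L(s+t+1,\pi\times\sigma)$ and an archimedean integral. The integral converges near $s_0$, since $\pi_\infty$ and $\sigma_\infty$ are tempered. We have $s_0+t\ge1$, and equality forces $j_i=0$, hence $\sigma\ne\pi$. So these terms are holomorphic at $s_0$.

The polar Laurent coefficients of $E(\phi,s)$ at $s_0$ thus have only exponents with negative coordinates. They are square-integrable by Langlands' criterion \cite[I.4.11]{MW}. The Casimir operator is therefore semisimple on them. Its eigenvalue on $E(\phi,s)$ has non-zero derivative at $s_0$, so the pole is at most simple. Hence the residues are eigenforms and satisfy (i). There are no logarithmic terms, because the infinitesimal character is regular.

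The constant term along $P$ contains $c(s)M_\infty(s)\phi$, where $M_\infty(s)$ is the standard archimedean intertwining operator to $\Ind_P(\pi|\det|^{-s}\otimes\Pi')$. The Gindikin--Karpelevich formula telescopes to
$$
c(s)=\frac{L(2s,\pi,\wedge^2)}{L(2s+1,\pi,\wedge^2)}\cdot
\frac{L(s-h,\pi)}{L(s+h+1,\pi)}\cdot
\prod_{l:\,j_l>0}\frac{L(s-j_l+\frac12,\pi\times\pi_l)}{L(s+j_l+\frac12,\pi\times\pi_l)} .
$$
At $s_0$ all denominators are absolutely convergent Euler products. If $j_i=0$, the first numerator has a pole. If $j_i>0$, it is non-zero and the numerator with $l=i$ has a pole.

The other numerators do not vanish. For $l\ne i$ the argument is the integer $k=j_i-j_l+1$. The gamma factors $\Gamma(k+|w\pm w'|)$ are finite there, because $|w-w'|\ge m_i+m_l$ by (a). For $L(s_0-h,\pi)$ the gamma factors $\Gamma(s_0-h+w)$ are finite, because $w>h$. The half-integer $s_0-h$ equals $\frac12$ only if $j_i=h$, and then (b) applies. So $c(s)$ has a pole at $s_0$. The operator $M_\infty(s)$ has no zero, as one sees on sections supported in the open Bruhat cell. Hence $c(s)M_\infty(s)\phi$ has a pole for some $K$-finite $\phi$.

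In the other terms of the constant term along $P$, the general linear factor carries either $\pi|\det|^{s}$ or a part of the cuspidal support of $\Pi'$. By regularity, their infinitesimal characters at $s_0$ differ from that of $\pi|\det|^{-s_0}$. So there is no cancellation, and the corresponding component of the constant term maps the residues non-trivially to $\Ind_P(\pi|\det|^{-s_0}\otimes\Pi')$. Choose an irreducible summand on which this map is non-zero. Property (ii) follows by induction in stages.
\end{proof}

\subsection{The archimedean component}

Let $\Pi$ be the module obtained for $\psi$, and put $\mathcal I=\Ind_Q\tau_\infty$. The module $\mathcal I$ is induced from a product of copies of $\GL_2(\R)$ and of $\Sp_{2h}(\R)$. For each $w=w_{ij}$, there are $m_i$ copies of $\GL_2(\R)$ which carry a twist of the discrete series of weight $2w+1$. Let $\xi\in\fk$ be the sum over all copies of $w$ times the generator of $\mathfrak{so}_2(\C)$ with eigenvalues $\pm1$. The eigenvalues $y_k$ of $\xi$ are the $\pm w_{ij}$, each $m_i$ times, and $0$, taken $h$ times. So the associated $\fq$ has the Levi group stated in Proposition~\ref{residual}, and $\dim\fu\cap\fp=R$.

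\begin{lem}\label{Ktypes}
We have $\Hom_K(\bigwedge^j\fp,\mathcal I)=0$ for $j<R$, and $\Pi\cong A_\fq$.
\end{lem}

\begin{proof}
The largest eigenvalue of $\xi$ on $\bigwedge^\pu\fp$ is $b=\sum_{k\le l}|y_k+y_l|$, with eigenspace $u\wedge\bigwedge^\pu(\fl\cap\fp)$. Fix $w=w_{ij}$ and $m=m_i$. By (a) there are $w-m-\frac12$ eigenvalues of absolute value less than $w$, and their sum is zero. So the pairs with $\max(|y_k|,|y_l|)=w$ contribute
$$
2m(m+1)w+2m(w-m-\tfrac12)w=mw(2w+1).
$$
Thus $b=\sum_{i,j}m_iw_{ij}(2w_{ij}+1)$. By Frobenius reciprocity, every $K$-type of $\mathcal I$ contains a vector of weight at least $2w+1$ for each copy of $SO(2)$. The eigenvalue of $\xi$ on this vector is at least $b$. This proves the first claim. It also shows that the only $K$-type which $\mathcal I$ can share with $\bigwedge^R\fp$ is the one generated by $u$.

The module $\Pi$ is unitary and has the infinitesimal character of the trivial representation. By \cite{SR} it is some $A_{\fq'}$. Let $R'$ be the lowest degree of its cohomology. Since $\Pi\subset\mathcal I$, we have $R'\ge R$. It remains to prove $R'\le R$, for then $A_{\fq'}$ contains the $K$-type generated by $u$.

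By \cite[Theorem 6.16]{VZ}, the continuous Langlands parameter $\nu\in\R^g_{\ge0}$ of $A_{\fq'}$ is half the sum of the positive restricted roots of its Levi group $L'$. A factor $\Sp_{2h'}(\R)$ contributes the coordinates $1,\dots,h'$. A factor $U(p,q)$ contributes $(p+q+1-2k)/2$ twice for each $1\le k\le\min(p,q)$, with total $pq$. Hence $\sum\nu_k=\dim\check D_{L'}=N-R'$.

On the other hand $\Pi\subset\mathcal I$ embeds in a principal series with real exponent $-\eta$, where
$$
\sum\eta_k=\sum_i2a_i\big(\tfrac12+\dots+(m_i-\tfrac12)\big)+(1+\dots+h)=N-R.
$$
The Langlands parameter dominates all such exponents: $\nu-\eta$ is a non-negative combination of positive roots \cite[IV.4]{BW}. Summing coordinates gives $N-R'\ge N-R$.
\end{proof}

\subsection{Proof of Proposition~\ref{residual}}

By Lemma~\ref{Ktypes}, the image of $\alpha_0$ in $H^R(\fg,K;\mathcal I)$ is non-zero, since there are no cochains of degree $R-1$. We now use the description of the restriction to a boundary face \cite{Sc}. The theorems of van Est and Kostant give
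$$
H^\pu(\Gamma'\ltimes N_Q(\Z);\C)=\bigoplus_vH^{\pu-l(v)}(\Gamma';F_v),
$$
naturally in the subgroup $\Gamma'\subset M(\Z)$. Here $v$ runs through the Kostant representatives, and the $F_v$ are irreducible $M$-modules with distinct infinitesimal characters. The restriction of $\alpha_0$ to $Q(\Z)$ is represented by its constant term.

By \cite[III.3.3]{BW} there is a unique $v$ with
\begin{equation}\label{induced}
H^\pu(\fg,K;\mathcal I)=H^{\pu-l(v)}(\mathfrak m,K\cap M;\tau_\infty\delta_Q^{1/2}\otimes F_v),
\end{equation}
where $\delta_Q$ is the modulus character. By Wigner's lemma, only the component of the constant term in Lemma~\ref{residue}(ii) contributes to the summand indexed by this $v$.

The right-hand side of \eqref{induced} is a tensor product of three factors. They are the cohomology of a cuspidal representation of the linear part $M_0$ of $M$, an exterior algebra coming from the centre of $M$, and $H^\pu(\LG_h)$. As $R$ is the lowest non-zero degree, the image of $\alpha_0$ has degree zero in the last two factors. So on $M_0(\Z)$ it gives a non-zero element of cuspidal cohomology. Cuspidal cohomology injects into group cohomology \cite{Bo}. Therefore $\alpha_0$ is non-zero on $M_0(\Z)\ltimes N_Q(\Z)$, which is a subgroup of $\Gamma_S(1)$. Distinct parameters with the same numerical data give distinct cuspidal representations of $M_0$, and hence independent classes.\qed

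\section{The zero-dimensional cusp}\label{s:cusp}

Let $y\in Y$ be the cusp given by the standard Lagrangian. The fibre $\varphi^{-1}(y)$ is a finite union of closures of torus orbits. Choose a disjoint union $T$ of smooth projective toric varieties which maps onto it.

\begin{prop}\label{cusp}
The kernel of $H^j(X;\Q)\to H^j(T;\Q)$ is contained in the kernel of $\res$. If a submotive $B\subset\IH^j(\ab g(n))$, of any level, contains no non-zero motivated class, then $\res B=0$.
\end{prop}

\begin{proof}
By \cite[8.2.7]{De}, a class on $X$ which vanishes on $T$ vanishes on $\varphi^{-1}(y)$. As $\varphi$ is proper, it then vanishes over a neighbourhood of $y$. Such a neighbourhood contains the quotient by $\Gamma_S(n)$ of
$$
\{\tau\in\HH_g:\ {}^tv(\operatorname{Im}\tau)v>C\text{ for all }v\in\Z^g\setminus\{0\}\}
$$
for large $C$. This set is convex, so the quotient has the cohomology of $\Gamma_S(n)$. This proves the first claim.

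For the second claim we may assume $n\ge3$. By semisimplicity, $B$ lifts to a submotive of the step of the perverse filtration on $H^j(X)$ of which $\IH^j$ is a quotient. The lift has the same restriction to $U$, because the other summands of $R\varphi_*\Q$ are supported on the boundary. The cohomology of $T$ is algebraic, so every morphism of motives $B\to H^j(T)$ is zero. Now apply the first claim.
\end{proof}

\section{Special subvarieties}\label{s:special}

\begin{prop}\label{special}
Let $g\ge7$. Every Hodge class of degree $4g-10$ in $J$ lies in the ideal $(\lambda_1,\dots,\lambda_g)$, and is annihilated by $\res$.
\end{prop}

We first determine the special subvarieties that can contribute.

\begin{lem}\label{codim}
Let $g\ge7$. A proper special subvariety $Z\subset U$ of codimension less than $2g-4$ lies in a Hecke translate of $\ab1\times\ab{g-1}$.
\end{lem}

\begin{proof}
Let $G'\subset\Sp(V)$ be the Hodge group of a very general point of $Z$, where $V=\Q^{2g}$. Every submodule of $V_\R$ is stable under the complex structure, hence symplectic. If $V_\R$ is an orthogonal sum of submodules of dimensions $2a\ge4$ and $2(g-a)\ge4$, then $Z$ has codimension at least $a(g-a)\ge2g-4$. So either $V_\R$ is irreducible, or it is the sum of two irreducible modules of dimensions $2$ and $2g-2$. In the second case the small summand is defined over $\Q$, since over $\C$ it is the sum of all constituents of dimension at most $2$. It gives an elliptic factor, as claimed.

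Suppose that $V_\R$ is irreducible. If it is not absolutely irreducible, then $G'(\R)$ lies in some $U(a,g-a)$, and $\dim Z\le g^2/4$. Otherwise $G'$ is semisimple and $V_\C$ is a tensor product of self-dual representations of its simple factors. Since the Hodge structure has only two types, exactly one factor is non-compact. By Satake's classification \cite{Sa} there are the following possibilities for it:
\begin{itemize}
\item $\Sp_{2a}(\R)$ in its standard representation, where $a\le g/2$ because $Z\ne U$;
\item $SO^*(2a)$ in its standard representation, where $a\le g/2$ because this representation is orthogonal;
\item $SU(a,1)$ in an exterior power, or $\mathrm{Spin}(a,2)$ in a spin or half-spin representation, where $\dim Z=a\le2g$.
\end{itemize}
In all cases $\dim Z\le\max(g^2/4,2g)$. For $g\ge7$ this is at most $N-(2g-4)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{special}]
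On $\Gamma_S(n)\backslash\HH_g$ the Hodge bundle is flat, because its automorphy factor is constant. Hence $\res\lambda_i=0$, and only the first claim needs proof.

Subvarieties of codimension greater than $2g-5$ support no class of degree $4g-10$. By Lemma~\ref{codim} it suffices to consider supports which are finite unions of images of finite maps
$$
C\times\ab{g'}(n')\longrightarrow U,\qquad g'=g-1,
$$
with $C$ an open modular curve. The lowest weight part of cohomology with such supports is spanned by Gysin images of lowest weight classes \cite[\S7]{Ja}. The weight filtration is strict, and polarizable Hodge structures are semisimple. So, modulo $(\lambda_1,\dots,\lambda_g)$, our class is a sum of Gysin images of Hodge classes of degree $2g-8$ on such products.

The lowest weight part of $H^j(\ab{g'}(n'))$ is the image of $L^2$-cohomology, compatibly with Hodge types \cite{Lo3}. Consider a representation $A_\fq$ of $\Sp_{2g'}(\R)$ whose Levi group has symplectic factor of rank $g'-r$. Its cohomology starts in degree at least
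$$
rg'-\frac{r(r-1)}2-\frac{r^2}4 .
$$
This function of $r$ is concave, and it is at least $2g'-2$ for $r=2$ and $r=g'$. So in degrees up to $2g-8=2g'-6$ only $r=0$ and $r=1$ occur. For $r=1$ the Hodge types $(p,q)$ satisfy $|p-q|=g'$. They cannot contribute to a Hodge class, even after multiplication with $H^1(C)$. For $r=0$ we get polynomials in the $\lambda$-classes of $\ab{g'}(n')$. Since $H^2(C)=0$, these are restrictions of the $\lambda$-classes of $U$. As $2g-8>0$, the projection formula finishes the proof.
\end{proof}

\appendix
\section{The Lie algebra $\fs$ and the cohomology of Grassmannians}

\begin{lem}\label{generate}
The Lie algebra $\fs$ is generated by $\Lambda$ and the $e_k$ with $k$ odd.
\end{lem}

\begin{proof}
As an $\mathfrak{sl}_2$-module, $\operatorname{End}V_d$ is multiplicity free, with highest weight vectors $1,x,\dots,x^{d-1}$. Those lying in $\fs_d$ are the odd powers. So the subalgebra in question maps onto each simple factor of $\fs$. The only isomorphic factors are $\fs_4$ and $\fs_5$. By Goursat's lemma it remains to exclude an isomorphism between them which preserves $e_1$ and $e_3$. On $V_5$ we have $e_3=e_1^3$. The five-dimensional representation of $\fs_4$ is generated by $v=1\wedge x\in\bigwedge^2V_4$, and there $e_3v=-x\wedge x^3$, whereas $e_1^3v=2\,x\wedge x^3$.
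\end{proof}

The next lemma is a case of Ginzburg's theorem \cite{Gi}. We prove it in order to fix the constants.

\begin{lem}\label{grass}
Let $S$ denote the tautological subbundle. There are isomorphisms
\begin{enumerate}
\item $H^\pu(\Gr(p,d);\Q)\cong\bigwedge^pV_d$, under which $k!\ch_k(S^\vee)$ acts as $e_k$;
\item $H^\pu(\LG_h;\Q)\cong\spin(V_{2h+1})$, under which $\frac{k!}2\ch_k(S^\vee)$ acts as $e_k$.
\end{enumerate}
Here $k$ is odd. In both cases $\mathsf H$ acts as the degree minus the complex dimension.
\end{lem}

\begin{proof}
For (1), multiply a symmetric polynomial in the Chern roots $x_1,\dots,x_p$ of $S^\vee$ by the Vandermonde determinant. This takes the Schubert basis to the monomial basis of $\bigwedge^pV_d$, and the other Schur polynomials to zero. The class $k!\ch_k(S^\vee)=\sum x_i^k$ acts as the derivation $x^k$.

For (2), let $\mathcal R=\Q[t_1,t_3,\dots]$ be the ring of Schur $Q$-functions. By \cite{Pr}, the map $t_k\mapsto\frac{k!}2\ch_k(S^\vee)$ identifies $H^\pu(\LG_h)$ with the quotient of $\mathcal R$ by the span of the $Q_\mu$ with $\mu_1>h$. Define operators $\phi_a$ on $\mathcal R$ by
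$$
\sum_{a\in\Z}\phi_az^a=\exp\Big(2\sum_{k\text{ odd}}\frac{t_kz^k}k\Big)
\exp\Big(-\sum_{k\text{ odd}}z^{-k}\frac\partial{\partial t_k}\Big).
$$
By \cite{Ji} we have $\phi_a\phi_b+\phi_b\phi_a=2(-1)^a\delta_{a,-b}$ and $Q_\mu=\phi_{\mu_1}\cdots\phi_{\mu_l}1$. Directly from the definition, $[t_k,\phi_a]=\phi_{a+k}$.

The kernel of $\mathcal R\to H^\pu(\LG_h)$ is $\sum_{a>h}\phi_a\mathcal R$, which is stable under $\phi_{-h},\dots,\phi_h$. Identify $\phi_a$ with $x^{a+h}$. Then $H^\pu(\LG_h)$ is a Clifford module for a multiple of the form on $V_{2h+1}$. It has dimension $2^h$, so it is absolutely irreducible. The operator $t_k-e_k$ commutes with the Clifford action and is therefore a scalar. Both terms have trace zero, so the scalar is zero. The same argument applies to $\mathsf H$.
\end{proof}

\end{document}
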